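\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[subsection]
\newtheorem{conj}[theor]{Conjecture}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Zhat}{\widehat{\ZZ}}
\newcommand{\AAf}{\mathbf A_{\mathrm f}}
\newcommand{\G}{\mathbf G}
\newcommand{\HH}{\mathbf H}
\newcommand{\MM}{\mathbf M}
\newcommand{\TT}{\mathbf T}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\MT}{\mathbf{MT}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Gal}{\mathrm{Gal}}
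\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{A short proof of the Andr\'e-Oort conjecture under the GRH.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Klingler and Yafaev: the
Andr\'e-Oort conjecture follows from the Generalized Riemann Hypothesis
for CM fields, and it holds unconditionally for special subvarieties
whose Mumford-Tate groups form a single conjugacy class. The proof uses
no ergodic theory, o-minimality, functional transcendence or
Bruhat-Tits theory. Its main tool is the fact that the stabiliser of an
analytic germ is Zariski closed. Any uniform zero-free half-plane
$\operatorname{Re}s>\theta$, $\theta<1$, can take the place of the GRH.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

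\subsection{The conjecture.}

This paper gives a new proof of the main theorem of Klingler and Yafaev
\cite{KY}. We start with the objects involved, for which \cite{De} and
\cite{Mi2} are general references.

Let $(\G,X)$ be a Shimura datum. Thus $\G$ is a connected reductive
$\QQ$-group and $X$ is a $\G(\RR)$-conjugacy class of morphisms
$h\colon \mathrm{Res}_{\CC/\RR}\G_m\to\G_\RR$ subject to the axioms of
\cite[2.1.1]{De}. For a compact open subgroup $K$ of $\G(\AAf)$ the set
$$
\Sh_K(\G,X)=\G(\QQ)\backslash X\times\G(\AAf)/K
$$
is a complex quasi-projective variety. We write $[h,g]$ for its points.
A subvariety is \emph{special} if it is the image of
$X_\HH^+\times\{g\}$, where $(\HH,X_\HH)$ is a Shimura subdatum,
$X_\HH^+$ is a connected component of $X_\HH$ and $g\in\G(\AAf)$.

The Mumford-Tate group $\MT(h)$ is the intersection of the
$\QQ$-subgroups of $\G$ through which $h$ factors. The point $[h,g]$ is
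special exactly when $\MT(h)$ is a torus. On a modular curve these are
the points with complex multiplication. The very general points of an
irreducible subvariety $V$ all have the same Mumford-Tate group up to
conjugation. This \emph{generic} group is written $\MT_V$, and $V$ is
\emph{Hodge generic} if $\MT_V=\G$.

Special points are dense in every special subvariety. Andr\'e and Oort
predicted that no other subvariety has this property.

\begin{conj}[Andr\'e-Oort]\label{AO}
An irreducible subvariety of $\Sh_K(\G,X)$ in which the special points
are Zariski dense is special.
\end{conj}

\subsection{The results.}

The following is \cite[theorem 1.2.2]{KY}. For sets of points it is
\cite[theorem 1.2.1]{KY}.

\begin{theor}[Klingler-Yafaev]\label{KYthm}
Let $\Sigma$ be a set of special subvarieties of a Shimura variety
$\Sh_K(\G,X)$. Suppose that at least one of the following holds.
\begin{enumerate}
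\item[$(1)$] The Dedekind zeta functions of CM fields satisfy the
Generalized Riemann Hypothesis (GRH).
\item[$(2)$] In some faithful representation $\G\hookrightarrow\GL_n$
the groups $\MT_V$, $V\in\Sigma$, are conjugate to one another under
$\GL_n(\QQ)$.
\end{enumerate}
Then the Zariski closure of $\bigcup_{V\in\Sigma}V$ is a finite union of
special subvarieties.
\end{theor}

We prove it under weaker assumptions.

\begin{theor}\label{main}
The conclusion of theorem~\ref{KYthm} holds under either of the
following assumptions.
\begin{enumerate}
\item[$(1')$] There is a $\theta<1$ such that no Dedekind zeta function
of a CM field has a zero with $\operatorname{Re}s>\theta$.
\item[$(2')$] A single number field splits the connected centres of all
the groups $\MT_V$, $V\in\Sigma$.
\end{enumerate}
\end{theor}

Clearly $(1)$ implies $(1')$ and $(2)$ implies $(2')$.

\begin{rem}
Brumley has asked whether a zero-free half-plane can replace the GRH in
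the approach of \cite{KY} (see \cite[section 5]{Daw2}). It can in the
variant given here. A recent preprint of Cureton and Thorner, quoted in
\cite{Liu}, asserts $(1')$ with $\theta=31/32$. If that result is
granted, theorem~\ref{main} yields conjecture~\ref{AO} unconditionally.
We have not verified it and do not use it.
\end{rem}

\subsection{Remarks on earlier work.}

Theorem~\ref{KYthm} has been proved along two lines. The first goes back
to Edixhoven \cite{Ed1,Ed2} and was developed in \cite{EY}, \cite{Ya},
\cite{UY1} and \cite{KY}. One intersects a subvariety with its image
under a Hecke correspondence at a small split prime, and compares
B\'ezout's theorem with the size of a Galois orbit. In \cite{KY} this
requires Iwahori subgroups, a comparison of degrees between Shimura
subdata, and lower bounds for Galois orbits of special subvarieties of
all dimensions \cite{UY1}. It also requires the equidistribution theorem
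of Clozel and Ullmo \cite{CU}, which rests on Ratner's theory. Daw
\cite{Daw1} replaced this last ingredient by Prasad's volume formula.

The second line is the strategy of Pila and Zannier. It combines the
Pila-Wilkie theorem \cite{PW}, the definability of the uniformisation
and the Ax-Lindemann theorem \cite{KUY}, a theorem of Ullmo \cite{Ul},
the height bounds of Daw and Orr \cite{DO}, and lower bounds for Galois
orbits, obtained under the GRH in \cite{Ts1} and \cite{UY2}.
Unconditional lower bounds, and with them conjecture~\ref{AO}, come from
\cite{Ts2}, \cite{BSY} and \cite{PST}; see also \cite{GZ}.

Our proof uses none of these results. Besides the foundations of the
theory of Shimura varieties (functoriality, canonical models, the
Baily-Borel compactification and the standard principal bundle), it uses
Andr\'e's monodromy theorem, Borel's density theorem, the rigidity of
semisimple Lie subalgebras, B\'ezout's theorem and classical estimates
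for number fields.

Several of its ideas are borrowed.
\begin{itemize}
\item The repeated intersection with a Hecke translate at one split
prime is the method of \cite{Ed2} and \cite{KY}.
\item Moonen \cite{Mo1,Mo2} showed that a special subvariety can be
recognised from its linearity at a single point, and he used Hecke
correspondences lifting Frobenius to produce such linearity. This is the
closest precedent we know for our criterion, theorem~\ref{criterion}.
Letting the stabiliser of a point act on a germ is also a feature of
Chai's work on Hecke orbits \cite{Ch}.
\item Section~\ref{sec:galois} rests on the familiar principle that a
relation between small split primes forces a small discriminant; compare
\cite{AD}, \cite{Ya} and \cite{EV}.
\item Theorem~\ref{thmB} is due to Ullmo \cite{Ul}, who derived it from
Ax-Lindemann. Richard and Ullmo \cite{RU} proved it again by dynamics
and o-minimality. Binyamini and Daw \cite{BD} and Baldi and Urbanik
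\cite{BU} study such questions on the principal bundle, as we do, but
rely on Ax-Schanuel. Our proof instead adapts the use of Borel density
in Gromov's centraliser theorem \cite{Gr}.
\end{itemize}
To our knowledge theorem~\ref{criterion} and the proof of
theorem~\ref{thmB} are new. They account for most of the simplification.

\subsection{Conventions.}

Subvarieties are closed and reduced, and ``irreducible'' means
irreducible over $\CC$. Number fields are subfields of
$\Qbar\subset\CC$. For a number field $F$, an \emph{$F$-irreducible}
subvariety is the union of the $\Gal(\Qbar/F)$-conjugates of an
irreducible subvariety defined over $\Qbar$. The identity component of a
real Lie group is marked by an exponent $+$.

\subsection{Organization of the paper.}

Section~\ref{sec:red} reduces theorem~\ref{main} to a statement on
special points, theorem~\ref{thmA}, and a statement on special
subvarieties of positive dimension, theorem~\ref{thmB}.
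Section~\ref{sec:prel} collects preliminaries. Theorem~\ref{thmB} is
proved in section~\ref{sec:pos}, and theorem~\ref{thmA} in
sections~\ref{sec:galois} to~\ref{sec:prime}.

\section{Reduction and strategy.}\label{sec:red}

\subsection{First reduction.}\label{first}

Call a pair $(Z,\Sigma)$ \emph{admissible} if $Z$ is an irreducible
subvariety, $\Sigma$ is a set of special subvarieties contained in $Z$
whose union is Zariski dense in $Z$, and $(1')$ or $(2')$ holds. An
irreducible component of the closure in theorem~\ref{main} forms an
admissible pair with the members of $\Sigma$ that it contains. So we
must show that $Z$ is special for every admissible pair. This is clear
if $Z$ is a point.

\begin{defi}\label{standard}
The \emph{standard situation} is the following. The group $\G$ is
semisimple and adjoint, of dimension $n\geq1$. It is embedded in $\SL_n$
by its adjoint representation and a basis of $\mathfrak g=\Lie\G$. The
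level is
$$
K=\G(\AAf)\cap\bigl(1+3M_n(\Zhat)\bigr).
$$
We fix a connected component $X^+$ of $X$ and put
$\Gamma=\G(\QQ)\cap\G(\RR)^+\cap K$. The map $\pi\colon h\mapsto[h,1]$
sends $X^+$ onto a connected component $S=\Gamma\backslash X^+$ of
$\Sh_K=\Sh_K(\G,X)$.

A \emph{lift} of an irreducible subvariety $Y\subset S$ is an
irreducible analytic component $\wt Y$ of $\pi^{-1}(Y)$.
\end{defi}

The lifts of $Y$ are permuted transitively by $\Gamma$, and each maps
onto $Y$.

We use the usual functoriality. Let $f$ be the morphism of Shimura
varieties induced by a morphism $\varphi$ of Shimura data. If $V$ is
special then $f(V)$ is special and $\MT_{f(V)}=\varphi(\MT_V)$. A
surjection of reductive groups is surjective on connected centres, so
$(2')$ passes to images. The irreducible components of the preimage of a
special subvariety are special. If $\ker\varphi$ is central then $f$ is
finite, and an irreducible subvariety is then special if and only if its
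image is.

\begin{lem}\label{reduction}
Let $(Z,\Sigma)$ be admissible, with $\dim Z>0$. In proving that $Z$ is
special we may assume, without increasing $\dim\G$, that we are in the
standard situation and that $Z$ is a Hodge generic subvariety of $S$.
\end{lem}

\begin{proof}
An admissible pair can be pushed forward along a finite $f$. If
$\varphi$ is injective and $Z$ lies in the image of $f$, the pair can
also be pulled back: choose an irreducible $Z'$ mapping onto $Z$ and,
for each $V\in\Sigma$, an irreducible subvariety of $Z'$ mapping onto
$V$. Neither operation affects whether $Z$ is special.

After a right translation by an element of $\G(\AAf)$, the variety $Z$
lies in the image of $X^+\times\{1\}$. Pull it back to the subdatum
defined by $\MT_Z$ (see section~\ref{monodromy}), where it becomes Hodge
generic, and push it forward to the adjoint datum. Finally pull it back
to the intersection of the given level with the standard one, and push
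it forward to the standard level.
\end{proof}

\subsection{Second reduction.}

The next two theorems are stated in the standard situation.

\begin{theor}\label{thmA}
Let $Z\subset S$ be an irreducible subvariety defined over $\Qbar$ and
let $\Sigma$ be a set of special points of $Z$. Assume $(1')$ or $(2')$.
Then all but finitely many points of $\Sigma$ lie on a special
subvariety of positive dimension contained in $Z$.
\end{theor}

\begin{theor}\label{thmB}
Let $Z\subset S$ be a Hodge generic irreducible subvariety. Suppose that
the special subvarieties of positive dimension contained in $Z$ have
Zariski dense union in $Z$. Then $\G$ has a connected normal
$\QQ$-subgroup $\G_1\neq1$ such that $\G_1(\RR)^+$ stabilises every lift
of $Z$.
\end{theor}

\begin{prop}
Theorems~\ref{thmA} and~\ref{thmB} imply theorem~\ref{main}.
\end{prop}

\begin{proof}
We argue by induction on $\dim\G$ and take $(Z,\Sigma)$ as in
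lemma~\ref{reduction}. Special subvarieties are defined over $\Qbar$,
hence so is $Z$. By theorem~\ref{thmA}, every member of $\Sigma$ apart
from finitely many points lies in a special subvariety of positive
dimension contained in $Z$. Since $\dim Z>0$, theorem~\ref{thmB}
applies.

As $\G$ is adjoint, $(\G,X)=(\G_1,X_1)\times(\G_2,X_2)$, and a lift of
$Z$ has the form $X_1^+\times A$ with $A\subset X_2^+$ analytic. If
$\G_2=1$ then $Z=S$. Otherwise let $f\colon S\to S_2$ be the projection
onto a connected component of a Shimura variety for $(\G_2,X_2)$. The
Zariski closure of $f(Z)$ and the $f(V)$, $V\in\Sigma$, form an
admissible pair. By induction this closure is special. It is also Hodge
generic, so it equals $S_2$. Therefore the constructible set $f(Z)$,
which is the image of $A$, has non-empty interior. Hence $A=X_2^+$ and
$Z=S$.
\end{proof}

\subsection{Strategy for proving theorem~\ref{thmA}.}

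The following sketch is not used in the proofs. Suppose first that $Z$
is a curve in a product of two modular curves and that $x$ is a smooth
special point of $Z$. A Frobenius element $\sigma$ at a suitable split
prime $l$ moves $x$ along one particular branch of a Hecke
correspondence, whose degree is bounded by a power of $l$. We ask
whether \emph{this branch} carries the germ of $Z$ at $x$ into $Z$.

If it does not, B\'ezout's theorem bounds the Galois orbit of $x$ by a
power of $l$. If it does, then by Galois conjugation the same is true at
$\sigma x$, $\sigma^2x$, and so on. Eventually we return to $x$. The
composite of the branches is a rotation of infinite order about $x$
which preserves the germ of $Z$. The germ is then preserved by a whole
circle of rotations, and this forces $Z$ to be special.

The same dichotomy is available in any dimension. Because we follow one
branch, we never need the irreducibility of a Hecke translate, as in
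\cite{EY}, or its substitute in \cite{KY}. When the branch does not
preserve the germ, we intersect and start again, in the same Shimura
variety and with the same prime. We end with a special subvariety
through $x$ whose Galois orbit has degree at most a fixed power of $l$
(theorem~\ref{bound}). If $l$ is small and the orbit of $x$ is large,
this subvariety cannot be $x$ itself.

\section{Preliminaries.}\label{sec:prel}

From now on we are in the standard situation. The varieties $\Sh_{K'}$,
for $K'\subset K$ open, carry their canonical models over the reflex
field $E$ of $(\G,X)$. The group $K$ is neat \cite[0.6]{Pi}, so each map
$y\mapsto[y,g]$ from $X$ to $\Sh_{K'}$ is a local isomorphism.

\subsection{Hecke correspondences and degrees.}\label{degrees}

For $a\in\G(\AAf)$ put $K_a=K\cap aKa^{-1}$. The maps
$$
p_1,\,p_a\colon\Sh_{K_a}\longrightarrow\Sh_K,\qquad
p_1[y,g]=[y,g],\quad p_a[y,g]=[y,ga],
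$$
are finite \'etale and defined over $E$. The degree of $p_1$ is at most
$[K:K_a]$.

Automorphic forms of a suitable weight embed the Baily-Borel
compactification of $\Sh_K$ in a projective space over $E$. We fix such
an embedding. Both $p_1$ and $p_a$ extend to the compactifications,
where $p_1^*\mathcal O(1)$ and $p_a^*\mathcal O(1)$ are isomorphic ample
line bundles (\cite[section 10]{BB}, \cite[8.1--8.3, 12.3]{Pi}). The
\emph{degree} of an equidimensional subvariety of $\Sh_K$ or of
$\Sh_{K_a}$ is the degree of its closure with respect to $\mathcal O(1)$
or to this common pull-back. The degree of a finite set is its
cardinality.

\subsection{Special points.}\label{reciprocity}

Let $x=\pi(h)$ be a special point, $\TT=\MT(h)$, and $L$ the splitting
field of $\TT$. The stabiliser of $h$ in $\G(\RR)$ is compact and
contains $\TT(\RR)$. Complex conjugation therefore acts by $-1$ on the
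characters of $\TT\neq1$, so $L$ is a Galois CM field. Its Galois group
permutes the weights of $\TT$ on $\mathfrak g$ faithfully, so
$[L:\QQ]\leq n!$. The Hodge cocharacter $\mu$ of $h$ is a cocharacter of
$\TT_L$, with weights $-1,0,1$ on $\mathfrak g$. Any $\QQ$-subgroup of
$\G$ through which $\mu$ factors contains $\TT$.

The field $L$ contains $E$. By the definition of the canonical model
\cite[2.2.3--2.2.5]{De}, an element of $\Gal(\Qbar/L)$ which corresponds
to a finite id\`ele $s$ under the (suitably normalised) Artin map sends
$[h,g]$ to $[h,\mathrm N_{L/\QQ}(\mu(s))g]$.

For each prime $l$ which splits completely in $L$, fix an embedding
$L\subset\QQ_l$ and put
$$
t_l=\mu(l)\in\TT(\QQ_l)\subset\G(\AAf).
$$
Take for $s$ the id\`ele equal to $l$ at the chosen place and to $1$
elsewhere. We obtain $\sigma_l\in\Gal(\Qbar/L)$ such that, at every
level,
\begin{equation}\label{frob}
\sigma_l[h,g]=[h,t_lg]\qquad\text{for all }g\in\G(\AAf).
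\end{equation}

\subsection{Monodromy.}\label{monodromy}

Let $Y\subset S$ be an irreducible subvariety and $\wt Y$ a lift. We
realise $\HH=\MT_Y$ as the smallest $\QQ$-subgroup of $\G$ through which
all points of $\wt Y$ factor. It underlies a Shimura subdatum
$(\HH,X_\HH)$, and $\wt Y$ lies in a connected component $X_\HH^+$ of
$X_\HH$ \cite[section 2]{Mo1}. (This holds for any Shimura datum.)

\begin{theor}[Andr\'e]
If $Y$ contains a special point, the Zariski closure of the stabiliser
of $\wt Y$ in $\Gamma$ contains $\HH^\der$.
\end{theor}

This is \cite[theorem 1 and proposition 2]{An}, applied to the variation
of Hodge structure that $\mathfrak g$ defines on a resolution of $Y$.
See also \cite[theorem 1.4]{Mo1}.

\begin{cor}\label{ideal}
Let $\mathfrak s$ be the Lie algebra of the stabiliser of $\wt Y$ in
$\G(\RR)^+$. If $Y$ contains a special point, then
$[\Lie\HH^\der(\RR),\mathfrak s]\subset\mathfrak s$.
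\end{cor}

\begin{proof}
The normaliser of $\mathfrak s$ is Zariski closed and contains the
stabiliser of $\wt Y$ in $\Gamma$.
\end{proof}

\subsection{Germs.}

Recall that $X^+$ is an open subset of its compact dual $X^\vee$, a flag
variety on which $\G_\CC$ acts algebraically.

\begin{lem}\label{germ}
Let a complex algebraic group act algebraically on a smooth variety,
fixing a point $w$. Then the stabiliser of any germ of analytic subset
at $w$ is Zariski closed.
\end{lem}

\begin{proof}
Let $\mathcal O$ be the analytic local ring at $w$, with maximal ideal
$\mathfrak m$, and let $I$ be the ideal of the germ. The group acts
algebraically on each finite-dimensional space
$\mathcal O/\mathfrak m^k$. By Krull's theorem
$I=\bigcap_k(I+\mathfrak m^k)$. So the stabiliser of $I$ is the
intersection of the stabilisers of the subspaces
$(I+\mathfrak m^k)/\mathfrak m^k$.
\end{proof}

\begin{lem}\label{global}
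Let $\wt Y$ be a lift of an irreducible subvariety $Y\subset S$, and let
$R$ be a connected Lie subgroup of $\G(\RR)$. Suppose that each element
of $R$ maps some non-empty open subset of $\wt Y$ into $\pi^{-1}(Y)$.
Then $R$ stabilises $\wt Y$.
\end{lem}

\begin{proof}
For $r\in R$ the identity principle gives $r\wt Y\subset\pi^{-1}(Y)$, so
$r\wt Y$ is a lift of $Y$. Some open subset of $X^+$ meets $\wt Y$ and
no other lift. Hence $r\wt Y=\wt Y$ for $r$ near $1$, and such elements
generate $R$.
\end{proof}

\section{Special subvarieties of positive dimension.}\label{sec:pos}

In this section we prove theorem~\ref{thmB}.

\subsection{The standard principal bundle.}

Put
$$
\Omega=\{(g,u)\in\G(\CC)\times X^\vee:\ gu\in X^+\},\qquad
P=\Gamma\backslash\Omega,
$$
where $\gamma(g,u)=(\gamma g,u)$. The map $(g,u)\mapsto(gu,g)$
identifies $P$ with the flat principal bundle
$\Gamma\backslash(X^+\times\G(\CC))$ over $S$. We need the following
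classical fact (\cite[section 3]{Ha}, \cite[III.3]{Mi1}).

\begin{theor}
The manifold $P$ has a structure of algebraic variety for which the
projection $P\to S$, the map $\beta\colon P\to X^\vee$ given by
$(g,u)\mapsto u$, and the connection form $\omega=g^{-1}dg$ are
algebraic.
\end{theor}

For $\xi\in\mathfrak g_\CC$ let $\partial_\xi$ be the vector field on
$P$ with local flow $(g,u)\mapsto(g\exp(s\xi),u)$. It is algebraic,
since it is the unique vector field with $\omega(\partial_\xi)=\xi$ and
$d\beta(\partial_\xi)=0$.

\subsection{Proof of theorem~\ref{thmB}.}

We construct a subvariety of $P$ which is stable under certain right
translations, and deduce that it is stable under left translations.

\subsubsection{The variety $W$}
Every special subvariety $V\subset Z$ of positive dimension can be
written $V=\pi(\HH_V(\RR)^+h_V)$, where $\HH_V\neq1$ is the derived
group of a Shimura subdatum. By the axioms of a Shimura datum, $\HH_V$
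has no $\QQ$-factor which is compact over $\RR$. By Borel's density
theorem \cite[theorem 4.10]{PR}, the group $\Gamma\cap\HH_V(\RR)^+$ is
therefore Zariski dense in $\HH_V$.

The connected semisimple subgroups of $\G_\CC$ form finitely many
conjugacy classes \cite{Ri}. Since $Z$ is irreducible, we can restrict
to a family of $V$, still with Zariski dense union in $Z$, for which
$\HH_{V,\CC}=g_V\MM g_V^{-1}$ with $g_V\in\G(\CC)$ and $\MM$ fixed. Put
$$
u_V=g_V^{-1}h_V,\qquad O_V=\HH_V(\RR)^+g_V\times\{u_V\}\subset\Omega .
$$
Let $W$ be the Zariski closure in $P$ of the union of the images of the
$O_V$, and let $\wt W$ be its full preimage in $\Omega$. The variety $W$
lies over $Z$ and dominates it.

Let $f$ be a regular function on a Zariski open subset of $P$ which
vanishes on $W$. For $\xi\in\Ad(g_V^{-1})\Lie\HH_V(\RR)$ the real flow
of $\partial_\xi$ preserves $O_V$, so $\partial_\xi f$ vanishes on the
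image of $O_V$. These $\xi$ span $\Lie\MM$ over $\CC$. Hence, for every
$\xi\in\Lie\MM$, the regular function $\partial_\xi f$ vanishes on the
images of all the $O_V$, and so on $W$. The same then holds for every
$\partial_\xi^kf$. Taylor's formula gives:
\begin{itemize}
\item[$(*)$] for $\xi\in\Lie\MM$, a trajectory of $\partial_\xi$ which
meets $\wt W$ stays in $\wt W$ as long as it stays in $\Omega$.
\end{itemize}

By generic smoothness, some non-empty smooth Zariski open subset of $W$
maps submersively to the smooth locus of $Z$. This subset meets the
image of some $O_V$. We fix this $V$ and write $\HH=\HH_V$. After
multiplying $g_V$ and $h_V$ by one element of $\HH(\RR)^+$, we may
assume that it contains the image of $w=(g_V,u_V)$. Let $A$ be the germ
of $\wt W$ at $w$. The map $(g,u)\mapsto gu$ sends every neighbourhood
of $w$ in $\wt W$ onto a neighbourhood of $h_V$ in $\pi^{-1}(Z)$.

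\subsubsection{From right to left translations}
For $a\in\HH(\CC)$ define automorphisms of $\G(\CC)\times X^\vee$ by
$$
\lambda_a(g,u)=(ag,u),\qquad \rho_a(g,u)=(g\,g_V^{-1}ag_V,\,u).
$$
They take the same value at $w$, and $a\mapsto\rho_a^{-1}\lambda_a$ is
an algebraic action of $\HH_\CC$ fixing $w$.

Let $a\in\HH(\RR)^+$, and write it as a product of exponentials. Then
$\rho_a$ is a composite of flows of fields $\partial_\xi$ with
$\xi\in\Lie\MM$. Along these flows $w$ stays in $O_V$, so all nearby
points stay in $\Omega$. By $(*)$, applied in both directions of time,
\begin{equation}\label{right}
\rho_aA\ \text{is the germ of }\wt W\text{ at }\rho_a(w)=\lambda_a(w).
\end{equation}

If moreover $a\in\Gamma$, then $\lambda_a$ preserves $\wt W$, and
\eqref{right} gives $\rho_a^{-1}\lambda_aA=A$. These elements are
Zariski dense in $\HH$. By lemma~\ref{germ} we conclude that
$\lambda_aA=\rho_aA$ for all $a\in\HH(\CC)$.

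Using \eqref{right} again, we see that for every $a\in\HH(\RR)^+$ the
map $\lambda_a$ sends a neighbourhood of $w$ in $\wt W$ into $\wt W$.
Hence $a$ sends a neighbourhood of $h_V$ in $\pi^{-1}(Z)$ into
$\pi^{-1}(Z)$. By lemma~\ref{global}, the group $\HH(\RR)^+$ stabilises
the lift $\wt Z$ of $Z$ through $h_V$.

\subsubsection{End of the proof}
The variety $Z$ is Hodge generic and contains a special point. By
corollary~\ref{ideal}, the Lie algebra of the stabiliser of $\wt Z$ is
an ideal of $\mathfrak g_\RR$. It therefore contains the ideal generated
by $\Lie\HH$. The latter is non-zero and defined over $\QQ$, so it is
the Lie algebra of a connected normal $\QQ$-subgroup $\G_1\neq1$. The
group $\G_1(\RR)^+$ stabilises $\wt Z$ and is normalised by $\Gamma$, so
it stabilises every lift of $Z$. \qed

\section{Galois orbits of special points.}\label{sec:galois}

In this section we attach an integer $c(x)$ to a special point
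$x=\pi(h)$. It controls both the primes we must avoid and the size of
the Galois orbit. We keep the notation of section~\ref{reciprocity}.

\subsection{The complexity of a special point.}

\begin{defi}
An element $q\in\G(\QQ)$ is a \emph{generator} at $h$ if the Zariski
closure of $q^\ZZ$ contains $\TT$.
\end{defi}

A generator commutes with $\TT$, so it fixes $h$. Conversely, any
$q\in\G(\QQ)$ fixing $h$ commutes with $\TT$, because $h$ factors
through its centraliser. Such a $q$ lies in a compact subgroup of
$\G(\RR)$, so it is semisimple with eigenvalues of absolute value $1$.

\begin{lem}\label{generator}
Let $l$ split completely in $L$ and let $j\geq1$. If $q\in\G(\QQ)$ fixes
$h$ and $t_l^{-j}q\in\GL_n(\ZZ_l)$, then $q$ is a generator at $h$.
\end{lem}

\begin{proof}
Diagonalise $q$ and $\TT$ simultaneously over $\Qbar$, and write
$q=\mathrm{diag}(\alpha_i)$ and $\mu(z)=\mathrm{diag}(z^{w_i})$. Extend
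$L\subset\QQ_l$ to an embedding $\Qbar\subset\Qbar_l$. The eigenvalues
$l^{-jw_i}\alpha_i$ of $t_l^{-j}q$ are units, so $\alpha_i$ has
valuation $jw_i$. Thus a relation $\prod\alpha_i^{k_i}=1$ implies
$\sum k_iw_i=0$. A closed subgroup of the diagonal torus is defined by
the characters trivial on it. Hence $\mu$ factors through the Zariski
closure of $q^\ZZ$. This closure is a $\QQ$-group, so it contains $\TT$.
\end{proof}

Generators exist. Indeed $\sigma_l^jx=x$ for some $j\geq1$. By
\eqref{frob} this means that some $q\in\G(\QQ)\cap t_l^jK$ fixes $h$,
and the lemma applies to $q$.

\begin{defi}
The \emph{complexity} $c(x)$ is the least integer $c\geq1$ such that
$cq\in M_n(\ZZ)$ for some generator $q$ at $h$.
\end{defi}

As $\Gamma\subset\SL_n(\ZZ)$, it does not depend on the choice of $h$
above $x$.

\begin{prop}\label{northcott}
Only finitely many special points of $S$ have a given complexity $c$.
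\end{prop}

\begin{proof}
The compact set $\G(\AAf)\cap c^{-1}M_n(\Zhat)$ is covered by finitely
many cosets $aK$. Suppose that a generator $q$ at $h$ lies in $aK$. Then
$[y,a]=[q^{-1}y,1]$ in $\Sh_K$ for all $y$. So, for $y$ near $h$, the
maps $p_1$ and $p_a$ agree at $[y,1]\in\Sh_{K_a}$ if and only if $q$
fixes $y$. In that case $y$ commutes with $\TT$, so it is fixed by the
geodesic symmetry $h(i)$, and $y=h$. Thus $[h,1]$ is an isolated point
of the algebraic set $\{p_1=p_a\}$, which has only finitely many
isolated points.
\end{proof}

\subsection{Good primes.}\label{good}

Put $c=c(x)$ and fix a generator $q_0$ with $cq_0\in M_n(\ZZ)$. The
minimal polynomial of $cq_0$ is monic, integral and separable, and its
roots have absolute value $c$. The absolute value $D$ of its
discriminant therefore satisfies
\begin{equation}\label{disc}
1\leq D\leq(2c)^{n^2}.
\end{equation}
The torus $\TT$ lies in the linear span of the powers of $q_0$. It is
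therefore split by the splitting field of this polynomial, and so $L$ is
unramified outside $D$.

\begin{defi}
A prime $l$ is \emph{good} for $x$ if it splits completely in $L$ and
does not divide $D$.
\end{defi}

\begin{lem}\label{index}
If $l$ is good for $x$, then $lt_l^{\pm1}\in M_n(\Zhat)$, and
$[K:K_{t_l^j}]\leq l^{2jn^2}$ for all $j\geq1$.
\end{lem}

\begin{proof}
Only the component at $l$ matters for the first claim. Since $l\nmid D$,
the ring $\ZZ_l[cq_0]\subset M_n(\ZZ_l)$ is the integral closure of
$\ZZ_l$ in $\QQ_l[q_0]$. The elements $lt_l^{\pm1}$ of $\QQ_l[q_0]$ have
eigenvalues among $1,l,l^2$, so they lie in this ring.

It follows that $t_l^{-j}kt_l^j\in K$ for every $k\in K$ congruent to
$1$ modulo $3l^{2j}$. These $k$ form a subgroup of $K$ of index at most
$l^{2jn^2}$.
\end{proof}

\begin{prop}\label{lower}
The points $\sigma_lx$, for $l<c(x)^{1/2}$ good for $x$, are pairwise
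distinct.
\end{prop}

\begin{proof}
Let $l\neq l'$ be good primes with $[h,t_l]=[h,t_{l'}]$. Then some
$q\in\G(\QQ)\cap t_lKt_{l'}^{-1}$ fixes $h$. It is a generator by
lemma~\ref{generator}, and $ll'q\in M_n(\ZZ)$ by lemma~\ref{index}.
Hence $c(x)\leq ll'$.
\end{proof}

\section{The local criterion.}\label{sec:crit}

\subsection{Situation.}\label{situation}

Let $F$ be a Galois number field containing $E$, and put $m=[F:\QQ]$.
Let $x=\pi(h)$ be a special point and $l$ a good prime for $x$. Put
$$
\sigma=\sigma_l^m,\qquad t=t_l^m .
$$
Then $\sigma$ fixes $F$, and $\sigma[h,g]=[h,tg]$ at every level.

For a subvariety $Y\subset\Sh_K$ and $g\in\G(\AAf)$, let $Y_g$ denote
the germ at $h$ of the analytic set $\{y\in X:[y,g]\in Y\}$. It is a
copy of the germ of $Y$ at $[h,g]$.

\subsection{The criterion.}

\begin{theor}\label{criterion}
Let $Y\subset\Sh_K$ be a subvariety defined over $F$, of which $x$ is a
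smooth point. If $Y_1\subset Y_t$, then the irreducible component of $Y$
through $x$ is special.
\end{theor}

\begin{proof}
Consider $p_1,p_t\colon\Sh_{K_t}\to\Sh_K$. The inclusion
$Y_g\subset Y_{gt}$ holds if and only if every irreducible component of
$p_1^{-1}(Y)$ through $[h,g]\in\Sh_{K_t}$ is contained in $p_t^{-1}(Y)$.
Both varieties are defined over $F$. So this property passes from
$[h,g]$ to $\sigma[h,g]=[h,tg]$, and we obtain
$$
Y_1\subset Y_t\subset Y_{t^2}\subset\cdots .
$$

Choose $j\geq1$ with $\sigma^jx=x$, and then $q\in\G(\QQ)\cap t^jK$
fixing $h$. We have $[y,t^j]=[q^{-1}y,1]$ for all $y$, so
$Y_{t^j}=qY_1$. Thus $Y_1\subset qY_1$. These germs are smooth of the
same dimension, so
$$
qY_1=Y_1 .
$$
By lemma~\ref{generator}, the element $q$ is a generator at $h$. Apply
lemma~\ref{germ} to the Zariski closure of $q^\ZZ$ acting on $X^\vee$.
It shows that $\TT(\CC)$ stabilises $Y_1$. In particular the circle
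$h(\CC^\times)$ does.

Let $V$ be the irreducible component of $Y$ through $x$, let $\wt V$ be
its lift through $h$, and let $\HH$, $X_\HH^+$ and $\mathfrak s$ be
attached to $\wt V$ as in section~\ref{monodromy}. By
lemma~\ref{global}, the algebra $\mathfrak s$ contains a generator $J$
of the Lie algebra of $h(\CC^\times)$. Let
$\Lie\HH^\der(\RR)=\mathfrak k\oplus\mathfrak p$ be the Cartan
decomposition at $h$. On $\mathfrak p$ the operator $\operatorname{ad}J$
is a non-zero multiple of the complex structure. So
corollary~\ref{ideal} gives
$$
\mathfrak p=[\mathfrak p,J]\subset\mathfrak s .
$$
Hence $\wt V$ contains $\exp(\mathfrak p)h=X_\HH^+$. Therefore
$\wt V=X_\HH^+$ and $V$ is special.
\end{proof}

\section{A special subvariety of small degree.}\label{sec:cut}

We remain in the situation of section~\ref{situation}. When the
criterion does not apply to a subvariety, we replace it by a smaller
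one.

\subsection{Lowering the dimension.}

We recall two facts on a projective variety of pure dimension $e$ and
degree $d$, defined over $F$, which is not the whole projective space.
First, a general linear projection defined over $F$ maps it finitely and
birationally onto a hypersurface of degree $d$ in $\PP^{e+1}$. Secondly,
the variety is the intersection of the cones over these hypersurfaces.
It is therefore the common zero set of forms of degree $d$ with
coefficients in $F$.

\begin{lem}\label{cut}
Let $Y\subset\Sh_K$ be an $F$-irreducible subvariety of degree $d$
containing $x$. Suppose that $Y$ is singular at $x$ or that
$Y_1\not\subset Y_t$. Then there is an $F$-irreducible subvariety $Y'$
with
$$
x\in Y'\subset Y,\qquad\dim Y'<\dim Y,\qquad\deg Y'\leq[K:K_t]\,d^2 .
$$
\end{lem}

\begin{proof}
Suppose that $Y$ is singular at $x$. Project its closure as above onto a
hypersurface with reduced equation $f=0$ over $F$. A finite birational
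morphism is an isomorphism over the smooth locus of its target, so the
image of $x$ is a singular point of the hypersurface. A non-zero partial
derivative of $f$ thus gives a form of degree $d-1$ over $F$ which
vanishes at $x$ but not on $Y$. As $Y$ is $F$-irreducible, this form
vanishes on no irreducible component of $Y$. By B\'ezout's theorem its
zero set on $Y$ has degree at most $d^2$. Let $Y'$ be an $F$-irreducible
component of this zero set through $x$.

Suppose now that $Y_1\not\subset Y_t$. Then $p_1^{-1}(Y)$ has an
$F$-irreducible component $Y^\sharp$ through $[h,1]\in\Sh_{K_t}$ with
$p_t(Y^\sharp)\not\subset Y$. By the projection formula,
$\deg Y^\sharp\leq[K:K_t]\,d$. Choose a form $f$ of degree $d$ over $F$
which vanishes on $Y$ but not on $p_t(Y^\sharp)$. The section $p_t^*f$
vanishes on no irreducible component of $Y^\sharp$. It does vanish at
$[h,1]$, because $p_t[h,1]=\sigma x\in Y$. Its zero set on $Y^\sharp$ is
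defined over $F$. Since $p_t^*\mathcal O(d)\simeq p_1^*\mathcal O(d)$,
this zero set has degree at most $d\deg Y^\sharp$. Let $Y'$ be the image
under $p_1$ of one of its $F$-irreducible components through $[h,1]$.
Taking the image does not increase the degree.
\end{proof}

\subsection{The bound.}

The next theorem needs neither $(1')$ nor $(2')$.

\begin{theor}\label{bound}
Let $Z\subset S$ be an irreducible subvariety defined over $F$, let
$x\in Z$ be a special point and let $l$ be a good prime for $x$. Then
there is a special subvariety $V$ with $x\in V\subset Z$ and
$$
\deg\bigl(\Gal(\Qbar/F)\cdot V\bigr)\leq
\bigl(l^{2mn^2}\deg Z\bigr)^{2^{\dim Z}} .
$$
\end{theor}

\begin{proof}
Start with $Y=Z$ and apply lemma~\ref{cut} as long as possible. Put
$b=l^{2mn^2}$. By lemma~\ref{index}, each step satisfies
$b\deg Y'\leq(b\deg Y)^2$. After at most $\dim Z$ steps we reach an
$F$-irreducible $Y$ which is smooth at $x$, satisfies $Y_1\subset Y_t$,
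and has degree at most $(b\deg Z)^{2^{\dim Z}}$. Its irreducible
component $V$ through $x$ is special by theorem~\ref{criterion}, and
$Y=\Gal(\Qbar/F)\cdot V$.
\end{proof}

\section{Choosing the prime.}\label{sec:prime}

It remains to find small good primes. This is the only place where
$(1')$ or $(2')$ is used.

\subsection{Counting good primes.}

The following proposition is a weak form of the effective Chebotarev
theorem; see \cite{FSW} for that theorem under a zero-free half-plane.
We include the classical argument.

\begin{prop}\label{primes}
Let $\Sigma$ be a set of special points of $S$, and assume $(1')$ or
$(2')$. Let $\epsilon>0$. If $x\in\Sigma$ and $c=c(x)$ is large enough,
then at least $c^{\epsilon/2}$ primes $l\leq c^\epsilon$ are good for
$x$.
\end{prop}

\begin{proof}
Implied constants are independent of $x$. Recall that $[L:\QQ]\leq n!$.
Put $B=c^\epsilon$ and
$$
\psi=\sum_{\mathrm N\mathfrak q^k\leq B}
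\Bigl(1-\frac{\mathrm N\mathfrak q^k}{B}\Bigr)\log\mathrm N\mathfrak q
=-\frac1{2\pi i}\int_{\operatorname{Re}s=2}
\frac{\zeta_L'}{\zeta_L}(s)\,\frac{B^s\,ds}{s(s+1)},
$$
where $\mathfrak q$ runs over the prime ideals of $L$ and $k\geq1$. We
claim that $\psi\sim B/2$ as $c\to\infty$.

Under $(2')$ there are only finitely many possible fields $L$, and the
claim follows from the prime ideal theorem.

Under $(1')$ we may assume $\theta\geq1/2$. Fix $\theta'\in(\theta,1)$,
and let $d_L$ be the absolute discriminant of $L$. The field $L$ has
bounded degree and is unramified outside $D$, so
$\log d_L=O(\log2D)=O(\log2c)$ by \cite[proposition 6]{Se} and
\eqref{disc}. The entire function $f(s)=(s-1)\zeta_L(s)$ has no zero in
$\operatorname{Re}s>\theta$. In this half-plane it satisfies the
convexity bound $|f(s)|\leq(d_L(|s|+2))^{O(1)}$ \cite{Ra}, and
$|f(s)|\gg1$ on $\operatorname{Re}s=2$. The Borel-Carath\'eodory
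inequality for $\log f$, on discs centred on this line, gives
$$
\frac{f'}{f}(s)=O\bigl(\log(d_L(|s|+2))\bigr)
\qquad\text{for }\theta'\leq\operatorname{Re}s\leq2 .
$$
Moving the contour to $\operatorname{Re}s=\theta'$, we obtain
$\psi=B/2+O(B^{\theta'}\log2c)$. This proves the claim.

The prime ideals above one rational prime $l$ contribute at most
$n!\log B$ to $\psi$. So the number of primes $l\leq B$ which contribute
is $\gg B/\log B$. If such an $l$ exceeds $B^{1/2}$, it lies below a
prime ideal of degree one. If moreover $l\nmid D$, then $l$ splits
completely in the Galois field $L$, and so it is good. These two
conditions exclude at most $B^{1/2}+O(\log2c)$ primes. For large $c$,
more than $B^{1/2}$ remain.
\end{proof}

\subsection{Proof of theorem~\ref{thmA}.}

Let $F$ be a Galois number field containing $E$ over which $Z$ is
defined. Put
$$
m=[F:\QQ],\qquad\kappa=2mn^2\cdot2^{\dim Z},\qquad
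C=(\deg Z)^{2^{\dim Z}} .
$$
Let $x\in\Sigma$ lie on no special subvariety of positive dimension
contained in $Z$. By proposition~\ref{northcott} it is enough to bound
$c=c(x)$. We may assume that $c$ is large enough for
proposition~\ref{primes} to apply with $\epsilon=1/(12\kappa)$ and with
$\epsilon=1/3$.

The first value gives a good prime $l\leq c^{1/(12\kappa)}$. The special
subvariety provided by theorem~\ref{bound} must be the point $x$, so
$$
|\Gal(\Qbar/F)\cdot x|\leq Cl^\kappa\leq Cc^{1/12}.
$$
The second value gives at least $c^{1/6}$ good primes up to $c^{1/3}$.
By proposition~\ref{lower},
$$
c^{1/6}\leq|\Gal(\Qbar/E)\cdot x|\leq m\,|\Gal(\Qbar/F)\cdot x| .
$$
Hence $c\leq(mC)^{12}$. This proves theorem~\ref{thmA}, and with it
theorems~\ref{main} and~\ref{KYthm}. \qed

\end{document}
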